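\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\bk}{\Bbbk}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sC}{\mathscr{C}}
\newcommand{\sD}{\mathscr{D}}
\newcommand{\sH}{\mathscr{H}}
\newcommand{\sM}{\mathscr{M}}
\newcommand{\sN}{\mathscr{N}}
\newcommand{\sP}{\mathscr{P}}
\newcommand{\sS}{\mathscr{S}}
\newcommand{\uS}{\underline{\mathscr{S}}}
\newcommand{\sT}{\mathscr{T}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\FM}{\mathsf{FM}}
\newcommand{\For}{\mathsf{For}}
\newcommand{\Kb}{K^{\mathrm{b}}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\uHom}{\underline{\operatorname{Hom}}}
\newcommand{\uEnd}{\underline{\operatorname{End}}}
\newcommand{\HHom}{\mathbb{H}\mathrm{om}}
\newcommand{\Kar}{\operatorname{Kar}}
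\newcommand{\Tilt}{\operatorname{Tilt}}
\newcommand{\Tw}{\operatorname{Tw}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\wone}{\widetilde{\mathbf{1}}}
\newcommand{\wo}{\widetilde{o}}
\newcommand{\wD}{\widetilde{\Delta}}
\newcommand{\wN}{\widetilde{\nabla}}
\newcommand{\uv}{{\underline{v}}}
\newcommand{\uw}{{\underline{w}}}
\newcommand{\JW}{{}^J W}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\simto}{\xrightarrow{\sim}}
\newcommand{\wstar}{\mathbin{\widehat{\star}}}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}

\title{Monoidal and parabolic Koszul duality for arbitrary Coxeter groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Koszul duality for the Hecke category of any Coxeter system, over any integral domain, and for any realization (balanced or not) satisfying Demazure surjectivity and Abe's condition on quantum binomial coefficients. The duality is a monoidal equivalence of triangulated categories. It has a parabolic version for every set of simple reflections, of finite type or not. This extends a theorem of Riche--Vay, which was conditional on an interchange law for free-monodromic convolution. As applications, we prove this interchange law and we compute the characters of parabolic tilting objects.
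\end{abstract}

\maketitle

\section{Introduction}

\subsection{Koszul duality for Hecke categories}

The Koszul duality of Be{\u\i}linson--Ginzburg--Soergel~\cite{bgs} was extended to flag varieties of Kac--Moody groups by Bezrukavnikov--Yun~\cite{by}. Working in characteristic $0$, they obtained a monoidal duality, a self-duality, and two dualities between sheaves on partial flag varieties and Whittaker sheaves. Achar--Makisumi--Riche--Williamson~\cite{amrw1,amrw2} proved modular versions for Cartan realizations of crystallographic Coxeter groups; their parabolic duality concerns parabolic subgroups of finite type. For Soergel bimodules, see also~\cite{makisumi}.

The most general result known to us is due to Riche--Vay~\cite[Theorems~7.1 and~7.4]{rv}. They prove the monoidal duality and the self-duality for a balanced realization of any Coxeter system over a field, under two special hypotheses. One is the existence of the Zamolodchikov relation in type $\mathsf{H}_3$, which has since been computed by Nechitailo~\cite{nechitailo} and Sandvik~\cite{sandvik}. The other is that the convolution of~\cite{amrw1} satisfies the interchange law on tilting objects. This law is known for Cartan realizations~\cite{amrw1} and for geometric and Soergel realizations~\cite[\S4.9]{rv}. A general proof was announced by Hogancamp--Makisumi (see~\cite[\S1.4]{rv}), but we know of no written account. Nor do we know of a parabolic duality for general Coxeter groups.

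\subsection{Statement}

Let $\fh$ be a realization of a Coxeter system $(W,S)$ over an integral domain $\bk$, and let $\fh^*$ be the dual realization. We use Abe's version $\sH(\fh)$ of the additive category of Bott--Samelson objects. Each subset $J\subset S$ gives rise to the following categories (see~\S\ref{ss:parabolic} and Section~\ref{sec:FM}):
\begin{itemize}
\item the antispherical quotient $\sN_J(\fh)$ of $\sH(\fh)$;
\item a spherical category $\sS_J(\fh)$ of one-sided singular Bott--Samelson objects, and the quotient $\uS_J(\fh)$ in which the right action of polynomials is killed;
\item a triangulated category $\FM_J(\fh)$ of curved complexes over $\sN_J(\fh)$, which is a right module over a monoidal triangulated category $\FM(\fh)$ of free-monodromic complexes.
\end{itemize}

\begin{theorem}\label{thm:main}
Assume that $\fh$ satisfies conditions \textup{(A1)} and \textup{(A2)} of~\S\ref{ss:conventions}, and let $J\subset S$ be arbitrary.
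\begin{enumerate}
\item There is a monoidal triangulated equivalence $\Phi:\Kb\sH(\fh^*)\simto\FM(\fh)$ sending Bott--Samelson objects to free-monodromic tilting objects.
\item There is a triangulated equivalence $\Phi_J:\Kb\sS_J(\fh^*)\simto\FM_J(\fh)$ compatible, through $\Phi$, with the right actions.
\item There is a triangulated equivalence $\varkappa_J:\Kb\uS_J(\fh^*)\simto\Kb\sN_J(\fh)$. It preserves standard and costandard objects, and exchanges direct summands of sums of shifted Bott--Samelson objects with tilting objects.
\end{enumerate}
All three functors take the shift $(1)$ to $\la1\ra=(-1)[1]$.
\end{theorem}

For $J=\varnothing$, part (3) is the equivalence $\mathsf{LE}(\fh^*,W)\simeq\mathsf{RE}(\fh,W)$ of~\cite{rv}, now unconditional. Even granting the announcement of Hogancamp--Makisumi, Theorem~\ref{thm:main} goes beyond~\cite{rv} in three ways. The ring $\bk$ need not be a field and $\fh$ need not be balanced. The monoidal duality holds for triangulated categories, not only for tilting objects. Finally, $J$ is arbitrary, and may generate an infinite group.

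\subsection{Strategy}

In~\cite{amrw2,rv} the functor $\V$ to bimodules is represented by the big tilting object, which exists only if $W$ is finite. The duality is then defined on generators, and relations are checked in finite parabolic subgroups. We instead define $\V$ for every $W$, by deleting from a complex all the terms $B_\uw$ with $\uw$ nonempty. This functor is visibly monoidal. We prove that it is fully faithful on tilting objects by showing that, on morphisms, it is injective with free cokernel, and then comparing ranks. The same argument works for all $J$.

Our model of $\FM(\fh)$ is a localization of a dg category of curved complexes, in which convolution is an ordinary tensor product. The use of curvature comes from~\cite{amrw1}, and our standard objects are the curved Rouquier complexes of Gorsky--Hogancamp~\cite{gh}. To our recollection the announced work of Hogancamp--Makisumi also uses curved complexes, and we claim no priority for this point of view.

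\subsection{Assumptions}

Conditions (A1) and (A2) are those of Abe~\cite{abe2}, and both are also assumed in~\cite{rv}. Hazi~\cite{hazi} has defined a diagrammatic Hecke category without (A1); we do not treat that setting. Apart from calculations with one simple reflection, the only result on Hecke categories used in the proof of Theorem~\ref{thm:main} is Theorem~\ref{thm:abe}.

\subsection{Applications}

In~\S\ref{ss:characters} we show that, over a field, the characters of the indecomposable tilting objects in $\Kb\uS_J(\fh^*)$ are given by the antispherical canonical basis of $\fh$. In~\S\ref{ss:interchange} we prove the interchange law for the original convolution of~\cite{amrw1}, in the setting of~\cite{rv}. This hypothesis can therefore be dropped from every statement of~\cite{rv}.

\section{Preliminaries}

\subsection{Conventions and assumptions}\label{ss:conventions}

The set $S$ is finite. The realization $\fh$ consists of a free $\bk$-module $V$ of finite rank and elements $\alpha_s^\vee\in V$, $\alpha_s\in V^*$ with $\la\alpha_s,\alpha_s^\vee\ra=2$, such that $s(y)=y-\la\alpha_s,y\ra\alpha_s^\vee$ defines an action of $W$ on $V$. We assume:
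\begin{enumerate}
\item[(A1)] the maps $\alpha_s:V\to\bk$ and $\alpha_s^\vee:V^*\to\bk$ are surjective;
\item[(A2)] if $s\neq t$ and $st$ has finite order $m$, both two-colored quantum binomial coefficients $\genfrac{[}{]}{0pt}{}{m}{k}$ attached to $\{s,t\}$ vanish for $0<k<m$ (this is~\cite[Assumption~1.1]{abe2}).
\end{enumerate}
The dual realization $\fh^*=(V^*,(\alpha_s),(\alpha_s^\vee))$ satisfies the same conditions. A superscript $\vee$ indicates an object attached to $\fh^*$.

Let $R=\operatorname{Sym}(V^*)$ and $R^\vee=\operatorname{Sym}(V)$, both generated in degree $2$. Their fraction fields are $Q$ and $Q^\vee$, and their augmentation ideals are $R_+$ and $R^\vee_+$. We set $M(1)^i=M^{i+1}$ and $\Hom^\bullet(M,N)=\bigoplus_n\Hom(M,N(n))$. Left and right multiplication by $f$ are denoted $f^L$ and $f^R$. On complexes we set $\la1\ra=(-1)[1]$.

We fix $J\subset S$. Let $W_J$ be the subgroup it generates, and let $\JW$ be the set of minimal representatives for $W_J\backslash W$. We will use Deodhar's lemma: if $x\in\JW$ and $s\in S$, then either $xs\in\JW$, or $xs=tx>x$ for some $t\in J$.

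An object of a triangulated category has a \emph{flag} with subquotients in a given class if it is a finite iterated extension of objects of that class.

\subsection{Abe's category}

Following~\cite{abe1}, let $\sC$ be the category of graded $R$-bimodules $M$, free of finite rank as right modules, equipped with a decomposition $M\otimes_RQ=\bigoplus_{w\in W}M_Q^w$ such that $mf=w(f)m$ for $m\in M_Q^w$ and $f\in R$. Morphisms are the bimodule maps respecting the decompositions. The tensor product over $R$, written by juxtaposition, makes $\sC$ monoidal, with $(MN)_Q^w=\bigoplus_{xy=w}M_Q^x\otimes_QN_Q^y$. Let $R_w$ be $R$ with right action twisted by $w$, placed in the component $w$. Then $R_xR_y=R_{xy}$, and $\one=R_e$ is the unit.

Let $s\in S$ and choose $\rho\in V^*$ with $\la\rho,\alpha_s^\vee\ra=1$. The object $B_s=R\otimes_{R^s}R(1)$ has one-dimensional components at $e$ and $s$. There are exact sequences of morphisms in $\sC$
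\begin{equation}\label{eq:ses}
\begin{gathered}
0\to R_s(-1)\xrightarrow{\eta'}B_s\xrightarrow{\epsilon}\one(1)\to0,\\
0\to \one(-1)\xrightarrow{\eta}B_s\xrightarrow{\epsilon'}R_s(1)\to0,
\end{gathered}
\end{equation}
where $\epsilon(f\otimes g)=fg$, $\epsilon'(f\otimes g)=fs(g)$, $\eta(1)=\rho\otimes1-1\otimes s(\rho)$ and $\eta'(1)=\rho\otimes1-1\otimes\rho$. We add a subscript $s$ when needed. Let $\beta:B_s\to B_sB_s(-1)$ send $f\otimes g$ to $f\otimes1\otimes g$. The following identities are checked on generators; in the second line $x\in V^*$ and the operators act on $B_s$:
\begin{gather}
\epsilon\eta=\alpha_s,\qquad \epsilon'\eta'=\alpha_s^L,\label{eq:barbell}\\
x^L-s(x)^R=\la x,\alpha_s^\vee\ra\,\eta\epsilon,\qquad x^L-x^R=\la x,\alpha_s^\vee\ra\,\eta'\epsilon',\label{eq:forcing}\\
(\id\otimes\epsilon)\beta=\id,\qquad(\epsilon'\otimes\id)\beta\eta=-\id_{R_s}\otimes\eta'.\label{eq:cup}
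\end{gather}
Moreover $\Hom^\bullet(B_s,\one)=R\epsilon$, and $B_s$ is self-dual with unit $\beta\eta:\one\to B_sB_s$.

For an expression $\uw=(s_1,\dots,s_r)$, let $B_\uw=B_{s_1}\cdots B_{s_r}$ and $u_\uw=1\otimes\cdots\otimes1\in B_\uw$. The category $\sH=\sH(\fh)$ has as objects the formal finite direct sums of the $B_\uw(n)$, with the morphisms of $\sC$.

\begin{theorem}[Abe {\cite[Theorem~3.9]{abe2}}]\label{thm:abe}
If $\uw$ and $\uw'$ are the two reduced expressions of the longest element of a finite parabolic subgroup of rank $2$, there is a morphism $B_\uw\to B_{\uw'}$ in $\sC$ sending $u_\uw$ to $u_{\uw'}$.
\end{theorem}

\subsection{Spherical and antispherical categories}\label{ss:parabolic}

For a coset $\xi\in W_J\backslash W$, put $M_Q^\xi=\bigoplus_{w\in\xi}M_Q^w$. The category $\sS_J$ has the same objects as $\sH$. Its morphisms are the graded \emph{right} $R$-linear maps $M\to N$ sending $M_Q^\xi$ into $N_Q^\xi$ for all $\xi$. Such maps are automatically left $R^{W_J}$-linear. Hence $\sS_\varnothing=\sH$, and for finite $W_J$ we recover the morphisms of Abe's one-sided singular Soergel bimodules, wherever the latter are defined in~\cite{abe3}. The category $\uS_J$ is obtained by applying $(-)\otimes_R\bk$ to graded morphism spaces.

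The category $\sN_J$ is the quotient of $\sH$ by the ideal generated by the morphisms $f^L$ with $f\in R_+$ and by the identities of the objects $B_tB$ with $t\in J$ and $B\in\sH$; see~\cite{rw,lw2}. Both $\sS_J$ and $\sN_J$ are right module categories over $\sH$. We write $o$ for the image of $\one$ in $\sN_J$, so that the quotient functor is $B\mapsto oB$.

By adjunction, every morphism $\one\to B_tB'$ factors through $\beta\eta_t$. Therefore
\begin{equation}\label{eq:HomN}
\Hom^\bullet_{\sN_J}(o,oB)=\Hom^\bullet(\one,B)\Big/\Big(R_+\Hom^\bullet(\one,B)+\sum_{t\in J}\Hom^\bullet(B_t,B)\circ\eta_t\Big).
\end{equation}
By~\eqref{eq:barbell} it follows that $\End^\bullet(o)=\bk$. In particular $\sN_S$ is the category of graded free $\bk$-modules of finite rank. We denote the quotient functor for $J=S$ by $\chi$. It discards the summands $B_\uw(n)$ with $\uw$ nonempty and reduces the remaining matrix entries modulo $R_+$. It is thus monoidal, and it factors through every $\sN_J$.

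\subsection{Homological lemmas}

The next three lemmas are standard.

\begin{lemma}\label{lem:perturb}
Let $\delta$ be an endomorphism of degree $1$ of a finite direct sum $X=\bigoplus_kX_k$ in a graded additive category. Assume that $\delta=\delta_-+\delta'$, where $\delta_-$ lowers $k$ by $1$ and no component of $\delta'$ lowers $k$. Assume that $h$ has degree $-1$, raises $k$ by $1$, commutes with $\delta^2$, and satisfies $\delta_-h+h\delta_-=\id$. Then $(X,\delta)$ is contractible.
\end{lemma}

\begin{proof}
The map $u=\delta h+h\delta$ commutes with $\delta$. It is invertible because $u-\id$ raises $k$. So $u^{-1}h$ is a contracting homotopy.
\end{proof}

\begin{lemma}\label{lem:nakayama}
Let $C$ be a bounded complex of graded free $R^\vee$-modules of finite rank, and let $\overline C=C\otimes_{R^\vee}\bk$.
\begin{enumerate}
\item If $H^a(\overline C)=0$ for $a>a_0$, then $H^a(C)=0$ for $a>a_0$, and $H^{a_0}(C)\otimes_{R^\vee}\bk\cong H^{a_0}(\overline C)$.
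\item If $H^a(\overline C)=0$ for $a\neq0$ and $H^0(\overline C)$ is graded free over $\bk$, then $H^a(C)=0$ for $a\neq0$ and $H^0(C)$ is graded free.
\end{enumerate}
\end{lemma}

\begin{proof}
If $H^a(C)=0$ for $a>m$, then $H^m(C)\otimes_{R^\vee}\bk\cong H^m(\overline C)$. So (1) follows from the graded Nakayama lemma. For (2), lift a basis of $H^0(\overline C)$ to cocycles. This gives a map from a free module to $C$, whose cone is acyclic by (1).
\end{proof}

\begin{lemma}\label{lem:real}
Let $\sD$ be a dg category with shifts and cones. Let $\sP$ be a full dg subcategory, closed under finite direct sums, whose morphism complexes have cohomology only in degree $0$. Then the inclusion extends to a fully faithful triangulated functor $\Kb(H^0\sP)\to H^0\sD$. This construction is compatible with dg functors and dg bifunctors preserving the given subcategories, and with associativity isomorphisms.
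\end{lemma}

\begin{proof}
Truncating morphism complexes gives dg functors $H^0\sP\leftarrow\tau_{\leq0}\sP\to\sD$, and the first is a quasi-equivalence. Pass to one-sided twisted complexes, which preserves quasi-equivalences~\cite{bk}. We obtain
\[
\Kb(H^0\sP)\xleftarrow{\sim}H^0\Tw(\tau_{\leq0}\sP)\to H^0\sD.
\]
The second functor is fully faithful on shifts of objects of $\sP$, hence everywhere. Dg functors, dg bifunctors and closed natural isomorphisms of degree $0$ pass to $\tau_{\leq0}$, to $H^0$ and to $\Tw$, compatibly with both arrows. This gives the last claim.
\end{proof}

\section{Standard and costandard objects}\label{sec:standard}

\subsection{Rouquier complexes}

Let $\Delta_s=(B_s\xrightarrow{\epsilon}\one(1))$ and $\nabla_s=(\one(-1)\xrightarrow{\eta}B_s)$, with $B_s$ in degree $0$. In $\Kb\sH$ we have distinguished triangles
\begin{equation}\label{eq:triangles}
\Delta_s\to B_s\to\one(1)\xrightarrow{[1]},\qquad\one(-1)\to B_s\to\nabla_s\xrightarrow{[1]}.
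\end{equation}
The decomposition $R=R^s\oplus\rho R^s$ and Gaussian elimination show, as in~\cite{rouquier}, that $\Delta_s$ and $\nabla_s$ are mutually inverse. We define $\Delta_\uw$ and $\nabla_\uw$ as products.

The results of this subsection are known for Soergel bimodules~\cite{rouquier,lw1} and for the diagrammatic category~\cite{arv}. We prove them in our generality, starting with a form of Libedinsky's light leaves induction~\cite{libedinsky}. For a reduced expression $\uw$ of $w$, let $p_\uw=\epsilon'\otimes\cdots\otimes\epsilon':B_\uw\to R_w(\ell(w))$.

\begin{lemma}\label{lem:lifting}
If $B\in\sH$, every morphism $B\to R_w$ in $\sC$, of any degree, factors through $p_\uw$.
\end{lemma}

\begin{proof}
We omit grading shifts. Since $(B_\uw)_Q^w$ is a line and $p_\uw(u_\uw)=1$, a morphism $B_\uw\to R_w$ is determined by its value on $u_\uw$. By Theorem~\ref{thm:abe} and Matsumoto's theorem, $p_\uw$ therefore factors through $p_{\uw'}$ for any other reduced expression $\uw'$ of $w$. So we may choose $\uw$ freely.

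We argue by induction on the length of the expression defining $B$, the case $B=\one$ being clear. Let $B=B'B_s$. By adjunction, we must lift any $\phi:B'\to R_wB_s$ along $p_\uw\otimes\id$.

Suppose that $ws>w$. By induction $(\id\otimes\epsilon')\phi$ lifts along $p_{(\uw,s)}$. After subtracting from $\phi$ the image of this lift, we may assume by~\eqref{eq:ses} that $\phi=(\id\otimes\eta)\psi$ with $\psi:B'\to R_w$. If $\widetilde\psi$ lifts $\psi$, then $(\id\otimes\eta)\widetilde\psi$ lifts $\phi$.

Suppose that $ws<w$, and take $\uw=(\uv,s)$. By induction $(\id\otimes\epsilon)\phi=p_\uw\theta$ for some $\theta:B'\to B_\uv B_s$. Subtract $(p_\uw\otimes\id)(\id\otimes\beta)\theta$ from $\phi$. By~\eqref{eq:cup} and~\eqref{eq:ses}, we may then assume that $\phi=(\id\otimes\eta')\psi$ with $\psi:B'\to R_{ws}$. If $\widetilde\psi:B'\to B_\uv$ lifts $\psi$, then $-(\id\otimes\beta\eta)\widetilde\psi$ lifts $\phi$, by~\eqref{eq:cup}.
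\end{proof}

\begin{prop}\label{prop:represent}
Let $\uw$ be a reduced expression of $w$. For $X\in\Kb\sH$, the map $p_\uw$ induces an isomorphism $\Hom(X,\nabla_\uw)\simto\Hom_{\Kb\sC}(X,R_w(\ell(w)))$.
\end{prop}

\begin{proof}
It suffices to treat shifts of objects $B\in\sH$. We use induction on $\ell(w)$. Write $\uw=(\uv,s)$ and $v=ws$. By induction and the self-duality of $B_s$, the map $\nabla_\uv\nabla_s\to R_v(\ell(v))\nabla_s$ becomes a quasi-isomorphism under $\Hom^\bullet(B,-)$. So does $R_v\nabla_s\to R_w(1)$, because
\[
0\to\Hom^\bullet(B,R_v(-1))\to\Hom^\bullet(B,R_vB_s)\to\Hom^\bullet(B,R_w(1))\to0
\]
is exact by Lemma~\ref{lem:lifting}.
\end{proof}

By Yoneda's lemma, $\nabla_w:=\nabla_\uw$ depends only on $w$ up to isomorphism. The same holds for $\Delta_w:=\Delta_\uw$, which is inverse to $\nabla_{w^{-1}}$. We also obtain, for $B\in\sH$,
\begin{equation}\label{eq:support}
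B_Q^w=0\quad\Longrightarrow\quad\Hom(B,\nabla_w(n)[i])=0\ \text{ for all }n,i.
\end{equation}

\begin{lemma}\label{lem:cosetflag}
Let $\sH_J\subset\sH$ consist of the sums of objects $B_\uw(n)$ with $\uw$ a word in $J$. Every $B\in\sH$ has a flag with subquotients $C\nabla_x$, and a flag with subquotients $C\Delta_x$, where $C\in\sH_J$ and $x\in\JW$.
\end{lemma}

\begin{proof}
By~\eqref{eq:triangles}, $\nabla_xB_s$ is an extension, in some order, of $\nabla_{xs}$ and $\nabla_x(\pm1)$. The same holds for $\Delta$. By induction and Deodhar's lemma, it remains to show that $\nabla_xB_s\cong B_t\nabla_x$ and $\Delta_xB_s\cong B_t\Delta_x$ when $xs=tx>x$.

Since $\Hom^{-1}(B_s,\one)=0$, the $\bk$-module $\Hom(\nabla_s,\one\la1\ra)$ is free of rank one, generated by the connecting morphism in~\eqref{eq:triangles}. As $\nabla_x$ is invertible, $\nabla_xB_s$ is the cocone of a generator of the rank one module $\Hom(\nabla_{xs},\nabla_x\la1\ra)$. The same is true of $B_t\nabla_x$, so these objects are isomorphic. Likewise $\nabla_{x^{-1}}B_t\cong B_s\nabla_{x^{-1}}$, and multiplying by $\Delta_x$ on both sides gives the second isomorphism.
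\end{proof}

\subsection{Orthogonality}

For $t\in J$ we have $o\Delta_t\cong o\la-1\ra$ and $o\nabla_t\cong o\la1\ra$. Hence
\begin{equation}\label{eq:coset}
o\Delta_{ux}\cong o\Delta_x\la-\ell(u)\ra,\qquad o\nabla_{ux}\cong o\nabla_x\la\ell(u)\ra\qquad(u\in W_J,\ x\in\JW).
\end{equation}
The \emph{standard} and \emph{costandard} objects of $\Kb\sN_J$ are the $o\Delta_x$ and $o\nabla_x$ with $x\in\JW$.

\begin{lemma}\label{lem:base}
If $y\in\JW$ and $y\neq e$, then $\Hom(o,o\nabla_y(n)[i])=0$ for all $n,i$.
\end{lemma}

\begin{proof}
For $X\in\Kb\sH$, let $h_X$ be the restriction of $\Hom(-,X)$ to $\sH_J$. It lies in the abelian category of additive contravariant functors on $\sH_J$. Let $C\in\sH_J$ and $x\in\JW$. If $x\neq e$, then $h_{C\nabla_x[i]}=0$ for all $i$, by adjunction and~\eqref{eq:support}. If $x=e$, this functor vanishes for $i\neq0$ and is representable for $i=0$. By Lemma~\ref{lem:cosetflag}, $h_B$ is therefore an iterated extension of representable functors for every $B\in\sH$. So $h_B$ is projective.

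Applying $B\mapsto h_B$ to the terms of $\nabla_y$ gives a bounded complex of projectives. It is acyclic by~\eqref{eq:support}, hence contractible. Now~\eqref{eq:HomN} expresses $\Hom^\bullet_{\sN_J}(o,oB)$ as an additive functor of $h_B$. Thus the complex $\Hom^\bullet_{\sN_J}(o,o\nabla_y)$ is contractible.
\end{proof}

\begin{prop}\label{prop:orth}
For $x,y\in\JW$, the module $\Hom(o\Delta_x,o\nabla_y(n)[i])$ is $\bk$ if $x=y$ and $n=i=0$, and is zero otherwise. For $x,y\in W$, the left $R$-module $\bigoplus_n\Hom_{\Kb\sH}(\Delta_x,\nabla_y(n)[i])$ is $R$ if $x=y$ and $i=0$, and is zero otherwise.
\end{prop}

\begin{proof}
Put $E(X,Y)=\bigoplus_{n,i}\Hom(oX,oY(n)[i])$. We use induction on $\ell(x)$. The case $x=e$ follows from Lemma~\ref{lem:base} and $\End^\bullet(o)=\bk$. Otherwise write $x=x's$ with $x'<x$. Then $x'\in\JW$ and $E(\Delta_x,\nabla_y)=E(\Delta_{x'},\nabla_y\nabla_s)$.

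Suppose that $ys>y$, so that $x\neq y$. If $ys\in\JW$, then $ys\neq x'$. If $ys\notin\JW$, then $y\neq x'$ and $o\nabla_{ys}\cong o\nabla_y\la1\ra$. In both cases we get zero by induction.

Suppose that $ys<y$. Then $y\neq x'$, so $E(\Delta_{x'},\nabla_y)=0$. Hence~\eqref{eq:triangles} gives
\[
E(\Delta_{x'},\nabla_y\nabla_s)\cong E(\Delta_{x'},\nabla_yB_s)\cong E(\Delta_{x'},\nabla_y\Delta_s)\cong E(\Delta_{x'},\nabla_{ys}),
\]
and we conclude by induction. The proof in $\Kb\sH$ is the same, starting from~\eqref{eq:support}; all the isomorphisms are left $R$-linear.
\end{proof}

A \emph{$(\Delta)$-flag} is a flag whose subquotients are standard objects shifted by powers of $(1)$. A \emph{$\la\Delta\ra$-flag} uses powers of $\la1\ra$ instead. We use the same terms for $\nabla$. Lemma~\ref{lem:cosetflag} and Proposition~\ref{prop:orth} give the following statement. (For the freeness in $\sN_J$, compare~\cite{lw2,hazi}.)

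\begin{cor}\label{cor:free}
Every object of $\sN_J$ has a $(\Delta)$-flag and a $(\nabla)$-flag. Graded morphism spaces are graded free of finite rank over $\bk$ in $\sN_J$, and as left $R$-modules in $\sH$.\qed
\end{cor}

\section{Free-monodromic categories}\label{sec:FM}

\subsection{Curved complexes}

Call a graded right $R^\vee$-module \emph{admissible} if it has a homogeneous basis with finitely many elements of degree $\leq n$ for each $n$. Consider formal finite sums $X=\bigoplus_jB_j\boxtimes M_j$. Here each $B_j$ is of the form $B_\uw(n)$, and each $M_j$ is a graded $R^\vee$-bimodule which is admissible as a right module. Morphisms are matrices with entries in the bigraded spaces
\[
\uHom^{a,b}(B\boxtimes M,B'\boxtimes M')=\Hom^a_{\sH}(B,B')\otimes_\bk\Hom^b(M,M'),
\]
composed factor by factor. We call $a$ the \emph{cohomological degree}. Let $(x_i)$ and $(y_i)$ be dual bases of $V^*$ and $V$. The endomorphisms
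\[
\Theta^L=\sum_ix_i^L\boxtimes y_i^L,\qquad\Theta^R=\sum_ix_i^R\boxtimes y_i^R
\]
have bidegree $(2,2)$ and commute with all morphisms.

An object of $\sM$ is such an $X$ together with $\delta\in\uHom^{1,1}(X,X)$ satisfying $\delta^2=\Theta^L-\Theta^R$. An object of $\sM_J$ is defined in the same way, with $\sN_J$ in place of $\sH$, admissible right modules in place of bimodules, and $\delta^2=-\Theta^R$. An object is \emph{finite} if all the $M_j$ have finite rank as right modules.

In both cases $df=\delta f-(-1)^af\delta$ is a differential on $\uHom(X,Y)$. We regard $\sM$ and $\sM_J$ as dg categories, with $\uHom^{i,i}$ in degree $i$. The shift $\la1\ra$ replaces $M_j$ by $M_j(1)$. The shift $(1)$ replaces $B_j$ by $B_j(1)$ and $\delta$ by $-\delta$. Then $[1]=(1)\la1\ra$ is the suspension, and cones are defined as usual. Let $\FM_J\subset H^0\sM_J$ be the triangulated subcategory of objects homotopy equivalent to finite ones. We write
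\[
\HHom(X,Y)=\bigoplus_n\Hom(X,Y\la n\ra).
\]

Applying $(-)\otimes_{R^\vee}\bk$ kills $\Theta^R$. This defines a dg functor $\For$ from $\sM_J$ to bounded below complexes over $\sN_J$: the term of $\For(X)$ in degree $b$ is $\bigoplus_jB_j(b)\otimes_\bk(M_j\otimes_{R^\vee}\bk)^b$. It commutes with the shifts and induces a functor $\FM_J\to\Kb\sN_J$.

\begin{lemma}\label{lem:For}
Let $X,Y\in\FM_J$, and put $E^a=\HHom(\For X,\For Y[a])$.
\begin{enumerate}
\item If $E^a=0$ for $a>0$, every morphism $\For X\to\For Y$ lifts to $\FM_J$.
\item If $E^a=0$ for $a\neq0$ and $E^0$ is graded free over $\bk$, then $\HHom(X,Y[a])=0$ for $a\neq0$. Moreover $\HHom(X,Y)$ is graded free over $R^\vee$, and $\HHom(X,Y)\otimes_{R^\vee}\bk\cong E^0$.
\item If $\For X=0$, then $X=0$. In particular, $\For$ reflects isomorphisms.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $X$ and $Y$ are finite. By Corollary~\ref{cor:free}, $\uHom(X,Y)$ is then a bounded complex of graded free $R^\vee$-modules of finite rank. Its reduction modulo $R^\vee_+$ has cohomology $E^a$ in cohomological degree $a$. Apply Lemma~\ref{lem:nakayama}, taking $Y=X$ for (3).
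\end{proof}

\subsection{Convolution}

We set
\[
(B\boxtimes M)(B'\boxtimes M')=BB'\boxtimes(M\otimes_{R^\vee}M').
\]
On morphisms we use the Koszul sign rule for the cohomological degree, where $B_\uw(n)$ has parity $\ell(\uw)+n$. The differential of $XY$ is $\delta\otimes\id+\id\otimes\delta$. It has the required square because $\Theta^R\otimes\id=\id\otimes\Theta^L$. Thus $\sM$ is a monoidal dg category with unit $\wone=\one\boxtimes R^\vee$, and it acts on the right on $\sM_J$. These operations preserve finite objects. Let $\wo=\wo_J$ be the object $o\boxtimes R^\vee$ of $\sM_J$, with $\delta=0$.

Let $K\in\sM$ be the object
\[
K=\bigoplus_k\one(k)\boxtimes\big(R^\vee\otimes\Lambda^kV\otimes R^\vee\big),\qquad
\delta=\sum_i(y_i^L-y_i^R)\,\partial_i+\sum_ix_i\,\theta_i.
\]
Here $\Lambda^kV$ is in degree $k$, the operator $\theta_i$ is exterior multiplication by $y_i$, and $\partial_i$ is contraction with $x_i$. Multiplication on the term $k=0$ defines a closed morphism $\pi:K\to\wone$.

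\begin{lemma}\label{lem:koszul}
\begin{enumerate}
\item For $Z\in\sM_J$, the morphism $\id\otimes\pi:ZK\to Z$ is a homotopy equivalence.
\item For $X,Y\in\sM$, the map $\uHom(KX,Y)\to\uHom(\wo_\varnothing KX,\wo_\varnothing Y)$ is a quasi-isomorphism.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Write $Z=\bigoplus B_j\boxtimes M_j$. Grade the cone by $k$, with $Z$ placed at $k=-1$. Up to signs, the part of the differential which lowers $k$ is that of the augmented Koszul complexes $M_j\otimes\Lambda V\otimes R^\vee\to M_j$. These are bounded exact complexes of graded free right modules, so they are contractible. Lemma~\ref{lem:perturb} applies.

(2) Take $J=\varnothing$. The map $\sigma:\wo\to\wo K$ given by $f\mapsto1\otimes1\otimes f$ is closed, because each $x_i$ acts by zero on $o$. It is a section of $\id\otimes\pi$, hence a homotopy equivalence by (1). So it suffices to show that the map $\uHom(KX,Y)\to\uHom(\wo X,\wo Y)$ obtained by precomposing with $\sigma\otimes\id$ is a quasi-isomorphism.

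Let $E$ be defined like $\uHom(X,Y)$, but with right module maps in place of bimodule maps. Then
\[
\uHom(KX,Y)=\bigoplus_k(\Lambda^kV)^*\otimes E,\qquad\uHom(\wo X,\wo Y)=\bk\otimes_RE,
\]
and our map is the projection to $k=0$ followed by reduction. Grade its cone by $k$, with $\bk\otimes_RE$ at $k=-1$. The terms of the differential coming from $\delta_X$ and $\delta_Y$ preserve $k$, and those coming from the $\partial_i$ raise $k$. The remaining terms lower $k$. Up to signs they form the augmented Koszul complex of the left $R$-module $E$. By Corollary~\ref{cor:free}, $E$ is a direct sum of modules $R\otimes_\bk N$, so this complex is contractible over $\bk$. Lemma~\ref{lem:perturb} applies again.
\end{proof}

Call $X\in\sM$ \emph{null} if $\wo_\varnothing X$ is contractible. Let $\mathsf Q$ be the Verdier quotient of $H^0\sM$ by the null objects.

\begin{prop}\label{prop:quotient}
\begin{enumerate}
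\item For $X,Y\in\sM$, the morphism $KX\to X$ is invertible in $\mathsf Q$, and $\Hom_{H^0\sM}(KX,Y)\simto\Hom_{\mathsf Q}(KX,Y)$. The functor $\wo_\varnothing(-):\mathsf Q\to H^0\sM_\varnothing$ is fully faithful.
\item Convolution makes $\mathsf Q$ a monoidal triangulated category acting on each $H^0\sM_J$.
\end{enumerate}
\end{prop}

\begin{proof}
By Lemma~\ref{lem:koszul}(1), the cone of $KX\to X$ is null. By Lemma~\ref{lem:koszul}(2), every morphism in $H^0\sM$ from $KX$ to a null object vanishes. This proves the first two claims, and the third then follows from Lemma~\ref{lem:koszul}(2).

Let $Y$ be null. Then $KY$ is null, so its identity vanishes in $H^0\sM$. Hence $ZY\simeq ZKY\simeq0$ for all $Z\in\sM_J$. Taking $Z=\wo_\varnothing X$ shows that $XY$ is null, and $YX$ is null by definition. So the null objects form a two-sided ideal which acts by zero, and (2) follows.
\end{proof}

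We define $\FM=\FM(\fh)$ as the strictly full triangulated subcategory of $\mathsf Q$ generated by the finite objects. It is monoidal, it acts on each $\FM_J$, and it embeds fully faithfully in $\FM_\varnothing$.

\subsection{Standard and tilting objects}

For $s\in S$ we define three finite objects of $\sM$. Maps to the right of $\boxtimes$ are those attached to $\fh^*$, and $\alpha_s^\vee$ acts on the left:
\begin{align*}
T_s&=(B_s\boxtimes R_s^\vee)\oplus(\one\boxtimes B_s^\vee),&\delta&=\epsilon\boxtimes\eta'+\eta\boxtimes\epsilon',\\
\wD_s&=(B_s\boxtimes R_s^\vee)\oplus(\one\boxtimes R_s^\vee(-1)),&\delta&=\epsilon\boxtimes1+\eta\boxtimes\alpha_s^\vee,\\
\wN_s&=(B_s\boxtimes R_s^\vee)\oplus(\one\boxtimes R_s^\vee(1)),&\delta&=\epsilon\boxtimes\alpha_s^\vee+\eta\boxtimes1.
\end{align*}
Let us check that $\delta^2=\Theta^L-\Theta^R$. On $B_s\boxtimes R_s^\vee$, the $s$-invariance of $\sum x_i\otimes y_i$ and~\eqref{eq:forcing} give
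\[
\Theta^L-\Theta^R=\sum_i(x_i^L-s(x_i)^R)\boxtimes y_i^L=\eta\epsilon\boxtimes\alpha_s^\vee.
\]
On $\one\boxtimes M$ we have $\Theta^L-\Theta^R=\sum x_i\boxtimes(y_i^L-y_i^R)$. This equals $\alpha_s\boxtimes\eta'\epsilon'$ for $M=B_s^\vee$, and $\alpha_s\boxtimes\alpha_s^\vee$ for $M=R_s^\vee$. We conclude by~\eqref{eq:barbell}.

The sequences~\eqref{eq:ses} for $\fh^*$, together with the identity of $B_s\boxtimes R_s^\vee$, give short exact sequences of objects of $\sM$. They split termwise as sequences of right modules, so they give distinguished triangles in $\FM$:
\begin{equation}\label{eq:Ttriangles}
\wD_s\xrightarrow{\iota}T_s\to\wone\la1\ra\xrightarrow{[1]},\qquad\wone\la-1\ra\xrightarrow{\widehat\eta}T_s\to\wN_s\xrightarrow{[1]}.
\end{equation}
There is also a closed morphism $\iota':\wN_s\to T_s\la2\ra$, equal to $\id\boxtimes\alpha_s^\vee$ on the first summand and to $\id\boxtimes\eta'$ on the second. We define $T_\uw$, $\wD_\uw$ and $\wN_\uw$ as products.

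\begin{lemma}\label{lem:FMstandard}
\begin{enumerate}
\item The objects $\wD_s$ and $\wN_s$ are mutually inverse in $\FM$. If $\uw$ is a reduced expression of $w$, then $\wD_w:=\wD_\uw$ and $\wN_w:=\wN_\uw$ depend only on $w$ up to isomorphism.
\item We have $\For(\wo\wD_w)\cong o\Delta_w$ and $\For(\wo\wN_w)\cong o\nabla_w$, and the analogue of~\eqref{eq:coset} holds in $\FM_J$.
\item For $x,y\in\JW$, the module $\HHom(\wo\wD_x,\wo\wN_y[a])$ is $R^\vee$ if $x=y$ and $a=0$, and is zero otherwise.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $X$ be a product of objects $\wD_s$ and $\wN_s$, and let $X_0$ be the corresponding product in $\Kb\sH$. The bimodules in $X$ are shifts of a single $R_z^\vee$, so $\For$ kills all the terms of $\delta$ involving a coroot. Thus $\For(\wo X)\cong oX_0$. (The two sign rules differ only by a change of sign of the differential in every second factor.)

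Since $X_0$ is invertible, the bigraded endomorphism ring of $oX_0$ is $\bk$. By Lemma~\ref{lem:For}, an isomorphism $oX_0\cong oY_0$ between two such objects lifts to an isomorphism $\wo X\cong\wo Y$. Taking $J=\varnothing$ gives (1). For $t\in J$ we have $oB_t=0$, and $R_t^\vee\cong R^\vee$ as right modules. So $\wo\wD_t\cong\wo\la-1\ra$ and $\wo\wN_t\cong\wo\la1\ra$, which completes (2). Part (3) follows from Proposition~\ref{prop:orth} and Lemma~\ref{lem:For}(2).
\end{proof}

The standard and costandard objects of $\FM_J$ are the $\wo\wD_x$ and $\wo\wN_x$ with $x\in\JW$. For $\xi\in W_J\backslash W$, let $n_\xi(\uw)$ be the number of sequences $(e_i)\in\{0,1\}^r$ with $s_1^{e_1}\cdots s_r^{e_r}\in\xi$. It is the dimension of $(B_\uw^\vee)_{Q^\vee}^\xi$.

\begin{prop}\label{prop:tilting}
\begin{enumerate}
\item For $z\in W$, the object $\wo T_\uw\wN_z$ has a $\la\nabla\ra$-flag.
\item The object $\wo T_\uw$ has a $\la\Delta\ra$-flag and a $\la\nabla\ra$-flag. In each of them, $n_{W_Jx}(\uw)$ subquotients are indexed by $x\in\JW$.
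\item We have $\HHom(\wo T_\uv,\wo T_\uw[a])=0$ for $a\neq0$, and likewise after applying $\For$. The $R^\vee$-module $\HHom(\wo T_\uv,\wo T_\uw)$ is graded free of rank $\sum_\xi n_\xi(\uv)n_\xi(\uw)$. Its reduction modulo $R^\vee_+$ is $\HHom(\For(\wo T_\uv),\For(\wo T_\uw))$.
\end{enumerate}
\end{prop}

\begin{proof}
The object $T_s\wN_z$ is an extension, in some order, of $\wN_{sz}$ and $\wN_z\la\pm1\ra$. To see this, use the second triangle in~\eqref{eq:Ttriangles} if $sz>z$, and the first one if $sz<z$. The same statement holds for $\wD$, with the two triangles exchanged. Induction and Lemma~\ref{lem:FMstandard}(2) give (1) and (2). Part (3) follows from (2), Proposition~\ref{prop:orth} and Lemma~\ref{lem:For}(2).
\end{proof}

\section{A functor $\V$}

\subsection{Statement}

Apply $\chi$ to the first factor of each term of $X\in\sM_J$. Since $\chi$ kills the curvature, we obtain a complex
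\[
\V^\bullet(X)=\bigoplus_j\chi(B_j)\otimes_\bk M_j
\]
of graded right $R^\vee$-modules, the cohomological degree being that of $\chi(B_j)$. For $X\in\sM$ the same formula gives a complex of bimodules, whose underlying complex of right modules is $\V^\bullet(\wo X)$. In particular it is acyclic if $X$ is null. So $\V=H^0\V^\bullet$ defines cohomological functors on $\FM_J$ and on $\FM$, which take $\la1\ra$ to $(1)$.

Since $\chi$ is monoidal, $\V^\bullet(XY)=\V^\bullet(X)\otimes_{R^\vee}\V^\bullet(Y)$. We obtain associative maps
\begin{equation}\label{eq:Vmonoidal}
\V(X)\otimes_{R^\vee}\V(Y)\to\V(XY).
\end{equation}
They are natural for morphisms in the homotopy categories, hence also for morphisms in $\FM$. For products of objects $T_s$, $\wD_s$ and $\wN_s$, the complex $\V^\bullet$ is concentrated in degree $0$, so~\eqref{eq:Vmonoidal} is an isomorphism. In particular
\[
\V(T_\uw)=B_\uw^\vee,\qquad\V(\wD_w)=R_w^\vee(-\ell(w)),\qquad\V(\wN_w)=R_w^\vee(\ell(w)).
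\]
It follows that $\V$ turns triangles of objects with $\la\Delta\ra$-flags, or with $\la\nabla\ra$-flags, into short exact sequences of free right modules of finite rank.

\begin{theorem}\label{thm:V}
For all expressions $\uv,\uw$, the functor $\V$ induces an isomorphism
\[
\HHom(\wo T_\uv,\wo T_\uw)\simto\Hom^\bullet_{\sS_J^\vee}(B_\uv^\vee,B_\uw^\vee).
\]
\end{theorem}

We prove this in~\S\ref{ss:proofV}, after a preliminary step.

\subsection{Saturation}

Call a pair $(X,Y)$ of objects of $\FM_J$ \emph{saturated} if the map
\[
\HHom(X,Y)\to\Hom^\bullet_{R^\vee}(\V X,\V Y)
\]
is injective with free cokernel. Here the target consists of all right module maps.

\begin{lemma}\label{lem:saturated}
The pair $(\wo T_\uv,\wo T_\uw)$ is saturated.
\end{lemma}

\begin{proof}
Restrict attention to objects $X$ with a $\la\Delta\ra$-flag and $Y$ with a $\la\nabla\ra$-flag. By Lemma~\ref{lem:FMstandard}(3) and the remarks above, both sides of the map are exact in $X$ and in $Y$. By the snake lemma, saturation is therefore stable under extensions in each variable.

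The pair $(\wo,\wo\wN_y)$ is saturated for $y\in\JW$. Indeed the map is the identity of $R^\vee$ if $y=e$, and its source is zero otherwise. By Proposition~\ref{prop:tilting}(1), the pair $(\wo,\wo T_\uw\wN_{x^{-1}})$ is saturated for every $x$.

Right convolution with $\wD_x$ is an autoequivalence of $\FM_J$. By~\eqref{eq:Vmonoidal}, it corresponds under $\V$ to tensoring with a shift of $R_x^\vee$, which only twists modules by an automorphism of $R^\vee$. So $(\wo\wD_x,\wo T_\uw)$ is saturated. We conclude using the $\la\Delta\ra$-flag of $\wo T_\uv$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:V}}\label{ss:proofV}

We first describe the decomposition of $B_\uw^\vee\otimes_{R^\vee}Q^\vee$ intrinsically. Let $x\in\JW$ and $\xi=W_Jx$. Let $U^\xi(\uw)$ be the $Q^\vee$-span of the images of the maps $\V(f)$, for $f\in\HHom(\wo\wD_x,\wo T_\uw)$. We claim that
\begin{equation}\label{eq:U}
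U^\xi(\uw)=(B_\uw^\vee)_{Q^\vee}^\xi.
\end{equation}
By Lemma~\ref{lem:FMstandard}(3) and Proposition~\ref{prop:tilting}(2), $\HHom(\wo\wD_x,\wo T_\uw)$ is free of rank $n_\xi(\uw)$. Since $\V(\wo\wD_x)$ has rank one, $\dim U^\xi(\uw)\leq n_\xi(\uw)$. So it suffices to prove the inclusion $\supset$.

The component of $B_\uw^\vee$ at $z\in W$ is spanned by the images of the maps $\gamma_1\otimes\cdots\otimes\gamma_r$, where $\gamma_i\in\{\eta_{s_i},\eta'_{s_i}\}$ and $z$ is the product of the $s_i$ for which $\gamma_i=\eta'_{s_i}$. Each of these images is the image of $\V(f)$ for some $f\in\HHom(\wD_z,T_\uw)$. This is seen by induction on $r$. Given $f:\wD_z\to T_\uw$ and a new letter $s$, we use (omitting shifts):
\begin{itemize}
\item $f\otimes\widehat\eta:\wD_z\to T_\uw T_s$ for the factor $\eta_s$;
\item $f\otimes\iota:\wD_{zs}\cong\wD_z\wD_s\to T_\uw T_s$ for the factor $\eta'_s$, if $zs>z$;
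\item $f\otimes\iota':\wD_{zs}\cong\wD_z\wN_s\to T_\uw T_s$ for the factor $\eta'_s$, if $zs<z$.
\end{itemize}
For $z\in\xi$, the object $\wo\wD_z$ is a shift of $\wo\wD_x$. This proves~\eqref{eq:U}.

Now let $g\in\HHom(\wo T_\uv,\wo T_\uw)$. By definition $\V(g)$ sends $U^\xi(\uv)$ into $U^\xi(\uw)$, so it is a morphism in $\sS_J^\vee$. Together with Lemma~\ref{lem:saturated}, this gives inclusions
\[
\HHom(\wo T_\uv,\wo T_\uw)\subset\Hom^\bullet_{\sS_J^\vee}(B_\uv^\vee,B_\uw^\vee)\subset\Hom^\bullet_{R^\vee}(B_\uv^\vee,B_\uw^\vee).
\]
The first module has rank $\sum_\xi n_\xi(\uv)n_\xi(\uw)$ by Proposition~\ref{prop:tilting}(3). The second has at most this rank, by its definition. So the quotient of the second by the first is torsion. It embeds in the quotient of the third by the first, which is free by Lemma~\ref{lem:saturated}. It is therefore zero.\qed

\section{Koszul duality}

\subsection{Monoidal and parabolic Koszul duality}

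We denote by $\underline\Delta_x^\vee$ and $\underline\nabla_x^\vee$ the images of $\Delta_x^\vee$ and $\nabla_x^\vee$ in $\Kb\uS_J^\vee$. For $x\in\JW$, these are its standard and costandard objects.

\begin{theorem}\label{thm:duality}
There are triangulated equivalences
\[
\Phi:\Kb\sH^\vee\simto\FM,\qquad\Phi_J:\Kb\sS_J^\vee\simto\FM_J,\qquad\varkappa_J:\Kb\uS_J^\vee\simto\Kb\sN_J,
\]
taking $(1)$ to $\la1\ra$, with the following properties.
\begin{enumerate}
\item The functor $\Phi$ is monoidal, and sends $B_\uw^\vee$, $\Delta_w^\vee$, $\nabla_w^\vee$ to $T_\uw$, $\wD_w$, $\wN_w$.
\item We have $\Phi_J(\one)\cong\wo$ and $\Phi_J(XY)\cong\Phi_J(X)\Phi(Y)$, compatibly with associativity.
\item The composition of $\varkappa_J$ with $\Kb\sS_J^\vee\to\Kb\uS_J^\vee$ is isomorphic to $\For\circ\Phi_J$. In particular $\varkappa_J(\underline\Delta_x^\vee)\cong o\Delta_x$ and $\varkappa_J(\underline\nabla_x^\vee)\cong o\nabla_x$.
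\end{enumerate}
\end{theorem}

\begin{proof}
\emph{Construction.} Let $T$ range over finite direct sums of objects $T_\uw\la n\ra$. Let $\sP$, $\sP_J$ and $\sP'_J$ be the full dg subcategories of objects homotopy equivalent to some $KT$, $\wo T$ and $\For(\wo T)$ respectively. They are taken in $\sM$, in $\sM_J$ and in bounded below complexes over $\sN_J$.

By Proposition~\ref{prop:quotient}(1), the map $KTKT'\to KTT'$ is a homotopy equivalence. So $\sP$ is closed under convolution. By Lemma~\ref{lem:koszul}(1), it preserves $\sP_J$ and $\wo\sP\subset\sP_J$. Also $\For(\sP_J)\subset\sP'_J$.

By Propositions~\ref{prop:quotient}(1) and~\ref{prop:tilting}(3), all three subcategories satisfy the hypothesis of Lemma~\ref{lem:real}. Theorem~\ref{thm:V} and Proposition~\ref{prop:tilting}(3) give equivalences
\[
H^0\sP\simeq\sS_\varnothing^\vee=\sH^\vee,\qquad H^0\sP_J\simeq\sS_J^\vee,\qquad H^0\sP'_J\simeq\uS_J^\vee.
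\]
They respect products by~\eqref{eq:Vmonoidal}, and they identify $\For$ with the quotient functor. Lemma~\ref{lem:real} now provides fully faithful functors $\Phi$, $\Phi_J$ and $\varkappa_J$, compatible with shifts, products, associativity and $\For$. For $\Phi$ we compose with $H^0\sM\to\mathsf Q$, which is fully faithful on the triangulated subcategory generated by $\sP$ by Proposition~\ref{prop:quotient}(1). Since $\Phi$ respects products and associativity and $\Phi(\one)\cong\wone$, it is monoidal.

The functor $\V$ sends $T_s\to\wone\la1\ra$ and $\wone\la-1\ra\to T_s$ to $\epsilon$ and $\eta$. Comparing~\eqref{eq:triangles} with~\eqref{eq:Ttriangles} gives $\Phi(\Delta_s^\vee)\cong\wD_s$ and $\Phi(\nabla_s^\vee)\cong\wN_s$. Monoidality and Lemma~\ref{lem:FMstandard}(2) give the remaining isomorphisms in (1) and (3).

\emph{Essential surjectivity of $\varkappa_J$.} The essential image is a triangulated subcategory stable under $\la1\ra$, hence under $(1)$. It contains the complex $\For(\wo T_\uw)$. The terms of this complex consist of one copy of $oB_\uw$ and of shifts of objects $oB_\uv$ with $\uv$ shorter than $\uw$. By induction on the length, the image contains every $oB_\uw$.

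\emph{Essential surjectivity of $\Phi_J$ and $\Phi$.} Let $X\in\FM_J$, and write $\For X\cong\varkappa_J(C)$. We use induction on the length of the complex $C$. If $C=0$, then $X=0$ by Lemma~\ref{lem:For}(3). Otherwise we may assume that the top term of $C$ is $C^0$. Then $\Hom(C^0,C(n)[a])=0$ for $a>0$. By Lemma~\ref{lem:For}(1), the morphism $\varkappa_J(C^0\to C)$ lifts to a morphism $\Phi_J(C^0)\to X$. The image of its cone under $\For$ is $\varkappa_J(C^{<0})$. By induction this cone lies in the image of $\Phi_J$, and hence so does $X$.

Finally, $\Phi_\varnothing$ is the composition of $\Phi$ with the fully faithful functor $\FM\to\FM_\varnothing$. So $\Phi$ is an equivalence too.
\end{proof}

\subsection{Tilting objects and self-duality}

Let $\sB$ be $\sN_J$ or $\uS_J^\vee$, and write $\Kar$ for the karoubian envelope. Let $\Tilt(\sB)$ be the karoubian envelope of the full subcategory of $\Kb\sB$ of objects having both a $\la\Delta\ra$-flag and a $\la\nabla\ra$-flag. In the setting of~\cite{rv}, with $J=\varnothing$, this is the category of tilting objects in the heart of the perverse t-structure. The next result completes the proof of Theorem~\ref{thm:main}.

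\begin{theorem}\label{thm:exchange}
The functor $\varkappa_J$ induces equivalences
\[
\Kar(\uS_J^\vee)\simto\Tilt(\sN_J)\qquad\text{and}\qquad\Tilt(\uS_J^\vee)\simto\Kar(\sN_J).
\]
\end{theorem}

\begin{proof}
Since $\varkappa_J$ takes $(1)$ to $\la1\ra$, it takes $\la1\ra$ to $(1)$. It therefore exchanges the two kinds of flags. So it suffices to show, for both choices of $\sB$, that the objects having a $(\Delta)$-flag and a $(\nabla)$-flag have karoubian envelope $\Kar(\sB)$.

Objects of $\sB$ have such flags. For $\sN_J$ this is Corollary~\ref{cor:free}. For $\uS_J^\vee$ it follows from Proposition~\ref{prop:tilting}(2) through $\varkappa_J$.

Conversely, let $X$ have such flags. By Proposition~\ref{prop:orth} (transported by $\varkappa_J$ if necessary), we have $\Hom(B,X[i])=0=\Hom(X,B[i])$ for $B\in\sB$ and $i\neq0$. Consider the stupid truncations of $X$. The morphism $X^{\geq1}\to X$ vanishes, so $X\to X^{\leq0}$ is a split monomorphism. Its composition with $X^{\leq0}\to X^{\leq-1}$ vanishes, so it factors through $X^0$. Thus $X$ is a retract of $X^0\in\sB$.
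\end{proof}

\subsection{Application to the characters of tilting objects}\label{ss:characters}

Assume that $\bk$ is a field. By~\cite{abe1}, the category $\Kar(\sH)$ is Krull--Schmidt, with indecomposable objects $B_w(n)$ for $(w,n)\in W\times\Z$. Here $B_w$ is a direct summand of $B_\uw$ for any reduced expression $\uw$ of $w$. The split Grothendieck ring is the Hecke algebra, with $v$ acting by $(1)$ and $[B_s]=H_s+v$. The standard basis element $H_y$ is then the class of $\Delta_y$. Write $[B_w]=\sum_{y\leq w}h^\fh_{y,w}H_y$, where $h^\fh_{w,w}=1$.

For $\cT\in\Tilt(\uS_J^\vee)$ and $y\in\JW$, the multiplicity $(\cT:\underline\Delta_y^\vee\la n\ra)$ is the dimension of $\Hom(\cT,\underline\nabla_y^\vee\la n\ra)$.

\begin{cor}
The indecomposable objects of $\Tilt(\uS_J^\vee)$ are, without repetition, the objects $\cT_x\la n\ra$ with $x\in\JW$ and $n\in\Z$, where $\cT_x=\varkappa_J^{-1}(oB_x)$. For $x,y\in\JW$ we have
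\[
\sum_n(\cT_x:\underline\Delta_y^\vee\la n\ra)\,v^n=\sum_{u\in W_J}(-v)^{\ell(u)}\,h^\fh_{uy,x}.
\]
\end{cor}

\begin{proof}
Consider the $\Z[v,v^{-1}]$-linear form
\[
[X]\mapsto\sum_{n,i}(-1)^i\dim\Hom(oX,o\nabla_y(n)[i])\,v^n
\]
on the Hecke algebra. By~\eqref{eq:coset} and Proposition~\ref{prop:orth}, it sends $H_{uz}$ to $\delta_{z,y}(-v)^{\ell(u)}$ for $u\in W_J$ and $z\in\JW$. For $X=B_x$ only $i=0$ contributes, by Corollary~\ref{cor:free}. Theorem~\ref{thm:duality} then gives the formula.

The formula shows that the objects $oB_x(n)$ with $x\in\JW$ are nonzero and pairwise nonisomorphic. Their endomorphism rings are quotients of local rings, so they are indecomposable. If $w\notin\JW$, then $w$ has a reduced expression starting in $J$, so $oB_w=0$. This classifies the indecomposable objects of $\Kar(\sN_J)$, and we conclude by Theorem~\ref{thm:exchange}.
\end{proof}

For $J=\varnothing$ this is~\cite[Corollary~7.5]{rv}.

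\subsection{Application to the interchange law}\label{ss:interchange}

Assume that $\bk$ is a field and that $\fh$ satisfies the conditions of~\cite[\S2.1]{rv}. The Elias--Williamson category is then equivalent to Abe's~\cite[Theorem~3.15]{abe2}. Let $\sT_{\mathrm{BS}}$ be the category of free-monodromic tilting objects $\widetilde\cT_\uw\la n\ra$ of~\cite{amrw1,rv}, with its operation $\wstar$. We recall the facts about it that we need.
\begin{enumerate}
\item[(a)] A free-monodromic complex~\cite[\S5.1]{amrw1} is a finite sum $\cF$ of objects $B_\uw(n)\la m\ra$, with an element $\delta\in\Lambda\otimes\uEnd(\cF)\otimes R^\vee$ satisfying $\delta^2+\kappa(\delta)=\Theta^R$. Here $\Lambda$ is the exterior algebra of $V^*$, generated in cohomological degree $1$, and $\kappa$ is the Koszul differential for the left $R$-action. Morphisms are the cohomology classes of bidegree $(0,0)$ in $\Lambda\otimes\uHom(\cF,\cG)\otimes R^\vee$ for the differential $\kappa+[\delta,-]$.
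\item[(b)] The sum underlying $\widetilde\cT_\uw$ is the product of the sums $\one\la-1\ra\oplus B_s\oplus\one\la1\ra$ over the letters $s$ of $\uw$. The image of $\widetilde\cT_\uw$ in $\Kb\sN_\varnothing$ is tilting; this is proved in~\cite[\S4.7]{rv} without the interchange law.
\item[(c)] For $f=r\otimes f'\otimes y:\cF\to\cG$ and $h=t\otimes h'\otimes z:\cF'\to\cG'$, convolution is defined in~\cite[\S6.2]{amrw1}, with the Koszul sign rule, by
\[
f\wstar h=\big(rf'\nu_\cF(t)\big)\otimes\big(\mu_{\cG'}(y)h'z\big).
\]
The map $\nu_\cF:\Lambda\to\Lambda\otimes\uEnd(\cF)$ preserves degrees and sends $1$ to $\id$. The map $\mu_{\cG'}$ represents the left monodromy action of $R^\vee$, which commutes with morphisms~\cite[\S5.2]{amrw1}.
\end{enumerate}

\begin{cor}
For composable pairs of morphisms $(g,f)$ and $(k,h)$ in $\sT_{\mathrm{BS}}$, we have $(g\circ f)\wstar(k\circ h)=(g\wstar k)\circ(f\wstar h)$. In other words, the hypothesis of~\cite[\S4.9]{rv} always holds.
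\end{cor}

\begin{proof}
Reduce modulo $\Lambda^{>0}$ and the left action of $R_+$, and substitute $-y$ for each $y\in V$. By (a), this defines a functor from free-monodromic complexes to $\FM_\varnothing$. It is fully faithful by Lemma~\ref{lem:perturb}, applied with $\delta_-$ the augmented Koszul differential as in the proof of Lemma~\ref{lem:koszul}(2).

Let $X$ be the image of an object of $\sT_{\mathrm{BS}}$. By (b) and Theorem~\ref{thm:exchange}, $\For X$ is a retract of $\For(\wo T)$ for some sum $T$ of objects $T_\uw\la n\ra$. The inclusion and the retraction lift by Lemma~\ref{lem:For}(1), and the composition of the lifts is invertible by Lemma~\ref{lem:For}(3). So $X$ is a retract of $\wo T$. By Theorem~\ref{thm:V}, the functor $\V'$ on $\sT_{\mathrm{BS}}$ obtained by killing $\Lambda^{>0}$ and applying $\chi$ is therefore faithful.

By (b), $\V'(\cF)=\chi(\cF)\otimes R^\vee$ is concentrated in cohomological degree $0$. Hence $\V'$ kills all elements of nonzero cohomological degree, and in particular $\nu_\cF(t)$ for $t\in\Lambda^{>0}$. The operators $\V'(\mu_\cF(y))$ make $\V'(\cF)$ an $R^\vee$-bimodule, functorially in $\cF$. Identify
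\[
\V'(\cF\wstar\cF')=\chi(\cF)\otimes\chi(\cF')\otimes R^\vee=\V'(\cF)\otimes_{R^\vee}\V'(\cF').
\]
In formula (c), only the terms with $r=t=1$ and with $f'$ and $h'$ of cohomological degree $0$ survive under $\V'$, and they carry no sign. Thus $\V'(f\wstar h)=\V'(f)\otimes_{R^\vee}\V'(h)$. The tensor product of bimodule maps satisfies the interchange law, and $\V'$ is faithful, so the result follows.
\end{proof}

\begin{thebibliography}{AMRW2}

\bibitem[Ab1]{abe1} N.~Abe, \emph{A bimodule description of the Hecke category}, Compos. Math. 157 (2021).

\bibitem[Ab2]{abe2} N.~Abe, \emph{A homomorphism between Bott--Samelson bimodules}, arXiv:2012.09414.

\bibitem[Ab3]{abe3} N.~Abe, \emph{On one-sided singular Soergel bimodules}, J. Algebra 633 (2023), 722--753.

\bibitem[AMRW1]{amrw1} P.~Achar, S.~Makisumi, S.~Riche and G.~Williamson, \emph{Free-monodromic mixed tilting sheaves on flag varieties}, arXiv:1703.05843.

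\bibitem[AMRW2]{amrw2} P.~Achar, S.~Makisumi, S.~Riche and G.~Williamson, \emph{Koszul duality for Kac--Moody groups and characters of tilting modules}, J. Amer. Math. Soc. 32 (2019), 261--310.

\bibitem[ARV]{arv} P.~Achar, S.~Riche and C.~Vay, \emph{Mixed perverse sheaves on flag varieties for Coxeter groups}, Canad. J. Math. 72 (2020).

\bibitem[BGS]{bgs} A.~Be{\u\i}linson, V.~Ginzburg and W.~Soergel, \emph{Koszul duality patterns in representation theory}, J. Amer. Math. Soc. 9 (1996).

\bibitem[BY]{by} R.~Bezrukavnikov and Z.~Yun, \emph{On Koszul duality for Kac--Moody groups}, Represent. Theory 17 (2013).

\bibitem[BK]{bk} A.~Bondal and M.~Kapranov, \emph{Enhanced triangulated categories}, Math. USSR-Sb. 70 (1991).

\bibitem[GH]{gh} E.~Gorsky and M.~Hogancamp, \emph{Hilbert schemes and $y$-ification of Khovanov--Rozansky homology}, Geom. Topol. 26 (2022).

\bibitem[Ha]{hazi} A.~Hazi, \emph{Some remarks on realizations defining diagrammatic Hecke categories}, arXiv:2608.02187.

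\bibitem[Li]{libedinsky} N.~Libedinsky, \emph{Sur la cat\'egorie des bimodules de Soergel}, J. Algebra 320 (2008).

\bibitem[LW1]{lw1} N.~Libedinsky and G.~Williamson, \emph{Standard objects in $2$-braid groups}, Proc. Lond. Math. Soc. 109 (2014).

\bibitem[LW2]{lw2} N.~Libedinsky and G.~Williamson, \emph{The anti-spherical category}, Adv. Math. 405 (2022), 108509.

\bibitem[Ma]{makisumi} S.~Makisumi, \emph{Modular Koszul duality for Soergel bimodules}, arXiv:1703.01576.

\bibitem[Ne]{nechitailo} L.~Nechitailo, \emph{Explicit $H_3$ relation in the diagrammatic Hecke category}, arXiv:2609.34053.

\bibitem[RV]{rv} S.~Riche and C.~Vay, \emph{Koszul duality for Coxeter groups}, Ann. Repr. Th. 1 (2024), 335--374. Numbering as in arXiv:2303.08267.

\bibitem[RW]{rw} S.~Riche and G.~Williamson, \emph{Tilting modules and the $p$-canonical basis}, Ast\'erisque 397 (2018).

\bibitem[Ro]{rouquier} R.~Rouquier, \emph{Categorification of $\mathfrak{sl}_2$ and braid groups}, Contemp. Math. 406 (2006).

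\bibitem[Sa]{sandvik} C.~Sandvik, \emph{Calculating double-leaf coefficients in the Hecke category}, arXiv:2610.05299.

\end{thebibliography}

\end{document}
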